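# An O(log\* n)-Competitive Binary Search Tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic online binary search tree on $n$ keys that serves every access sequence $X$ at cost $O((\mathrm{OPT}(X)+n)\log^* n)$, where $\mathrm{OPT}(X)$ is the cost of the best offline tree. This improves the $O(\log\log n)$ competitive ratio of Tango trees.

The algorithm is combinatorial and uses no reference tree. In the analysis, we join our tree and the optimal tree into a right-angled hyperbolic polyhedron and take its volume as the potential.

## 1 Introduction

A binary search tree (BST) may restructure itself between accesses, and on many sequences this reduces the cost per access far below $\log n$. Sleator and Tarjan [18] conjectured that splay trees are within a constant factor of the best offline BST on every sequence. Whether any online BST has this property is the dynamic optimality problem.

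Tango trees [10] are $O(\log\log n)$-competitive, as are multi-splay trees [23]. Recent work has brought the classical candidates close to this ratio. Chmel et al. [6] proved $O(\log\log n\cdot\log^2\log\log n)$ for splay trees. Lewenstein [16], improving on Guo et al. [13], proved $O(\log\log n)$ for Greedy.

To our knowledge, no ratio $o(\log\log n)$ was known, even for a polynomial-time offline algorithm. One obstacle is the lack of suitable lower bounds. Tango trees are analyzed against the first bound of Wilber [24], which can be a factor $\Omega(\log\log n)$ below the optimum [15]; see also [5]. Wilber's second bound is not tight either [4].

**Results and Implications.** We show that the $\log\log n$ barrier can be broken by presenting an $O(\log^* n)$-competitive BST. It also gives a polynomial-time approximation of the offline optimum with the same ratio. We do not prove dynamic optimality. The factor $\log^* n$ comes from a single counting argument, in Section 4.

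Hyperbolic volume was first used to bound rotations by Sleator, Tarjan and Thurston [19]. We combine it with the cutting inequality of Agol, Storm and Thurston [2], which Inoue [14] applied to right-angled polyhedra. Paying for a flip with an ideal octahedron follows Agol [1], and monotonicity under simplicial maps follows Milizia [17]. Section 4 uses an iterated logarithm in the manner of Cole and Vishkin [8], for a problem related to Sundar's counting of turns [21].

### 1.1 Preliminaries

**The BST model.** The keys are $1,\dots,n$, and $X=(x_1,\dots,x_m)$. To access $x_t$, an algorithm chooses a connected set of nodes containing the root and $x_t$. It rearranges this set, preserving the search order, and pays its size. Up to constant factors this is the usual model of pointer moves and rotations.

We write $\mathrm{OPT}=\mathrm{OPT}(X)\ge m$ for the least offline cost. Two BSTs on the same $k$ keys differ by at most $2k$ rotations [19]. Hence some sequence of $O(\mathrm{OPT})$ rotations brings $x_1,\dots,x_m$ to the root in turn.

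**Split trees.** A *split tree* is a BST that can move any requested key to its root so that both subtrees of the root are again split trees. Building one on $k$ keys, together with any online sequence of such requests in it and its pieces, costs $O(k)$ in the BST model [9].

**Padding.** We work with keys $1,\dots,N$, where $N=3n+2$, and replace an access to $x$ by an access to $3x$. To recover a BST on $n$ keys, partition $[N]$ into $n$ intervals, the $x$th containing $3x$. As the root of any range of intervals, take the interval containing the shallowest key of the range. An access changes only the intervals that meet its chosen set, and these form a connected set at the root. So the cost does not increase.

Throughout, $\lambda=1+\log^* N$ and logarithms are binary.

### 1.2 Our Results

**Theorem 1.** *There is a deterministic, polynomial-time online BST, Fan-BST, that serves every sequence $X$ from any initial tree at cost $O((\mathrm{OPT}(X)+n)\log^* n)$.*

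**Corollary 2.** *One online BST satisfies the bound of Theorem 1, the working set bound and the dynamic finger bound, each with additive overhead $O(n\log n)$.*

*Proof.* Demaine, Iacono, Langerman and Özkan [11] combine two online BSTs into one that meets both of their amortized bounds, up to a constant factor and an additive $O(f(n))$, where $f(n)\ge n$. They require that each access cost $O(f(n))$. They also require that restarting on a contiguous subsequence increase its bound by at most a constant factor plus $O(f(n))$.

With $f(n)=n\log n$, this holds for the two bounds of splay trees [7, 11, 18]. It holds for Theorem 1 because an optimal execution restricts to every contiguous subsequence. ∎

**Organization and Roadmap.** Section 2 presents Fan-BST and expresses its cost through three counts: fans, turns and splits. Section 3 bounds the fans by hyperbolic volume. Section 4 bounds the turns. Section 5 bounds the splits and proves Theorem 1.

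## 2 Fan-BST

**Structural Terminology.** Let $T$ be an ordered rooted tree with leaves $w_0,\dots,w_N$, in which $w_0$ and $w_N$ are children of the root. Draw $T$ in a disc bounded by the cycle $w_0w_1\cdots w_N$.

Key $i$ is *owned* by the lowest common ancestor $F$ of $w_{i-1}$ and $w_i$. The paths from $F$ to these leaves, without $F$, are the *left* and *right columns* of $i$. A *rung* is an edge joining the two columns. The boundary edge $w_{i-1}w_i$ is the lowest rung.

A *state* consists of $T$ and a triangulation $H\supseteq T$ of the disc in which the region of each key is triangulated by rungs. The one remaining region is the triangle formed by the root, $w_0$ and $w_N$. No rung joins a vertex to its ancestor, and two leaves are adjacent only along the boundary.

The triangles of a key form a stack, and the top one contains the owner. The lowest rung of a triangle is its *base*. The ends of the base are its *left* and *right corners*, and the third vertex is its *apex*. A triangle below the top is *left* or *right* according to the column containing its tree edge.

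The children of the root form the *rim*. Consecutive rim vertices are joined by a rung, called a *rim edge*. Apart from $w_0w_N$, there are no other edges between rim vertices. A state is *clean* if every internal vertex has at least six children.

**Our Approach.** Each access creates a new root and enlarges it along the search path. It passes each vertex on the side with fewer children, and cuts through the vertex if both sides are large. The rungs record enough history to decide which neighboring vertices are lifted on the way.

### 2.1 Operations on a State

**ADT.** Let $R$ denote the root. Each of the following operations produces a state.

- **Open.** Insert a new root in the triangle $(R,w_0,w_N)$. Its children are $w_0$, the old root, and $w_N$.
- **Flip$(AB)$**, for a rim edge not on the boundary, with $A$ left of $B$. Suppose the triangle below $AB$ is left, so it is $(A,A',B)$ with $A'$ the last child of $A$. Replace $AB$ by $RA'$ and make $A'$ a child of $R$. We require that $A$ have another child. The case of a right triangle is symmetric.
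- **Split$(F,Y)$**, for a rim vertex $F$ and a child $Y$ that is neither first nor last. Cut along $RF$ and $FY$, dividing $F$ into a left copy $F^-$ and a right copy $F^+$, and add the edge $RY$. The vertices $F^-,Y,F^+$ replace $F$ on the rim.
- **Remove$(A)$**, for a rim vertex with one child and degree four in $H$. Contract the edge $RA$.

To *dissolve* an internal rim vertex $A$, flip the rim edge on its left until the next flip would lift its only remaining child. Do the same on its right, and then apply Remove. The net effect on $H$ is to contract $RA$.

**Implementation.** Each internal vertex stores its keys in a split tree, and its children hang at the external positions. This defines the actual BST.

Each operation moves at most two keys from a rim vertex to the root. We do this by requests to the split tree of that vertex. The moved keys form a connected set at the top of the BST. At the end of the access we build a split tree on them. The total BST cost is therefore $O(N)$ plus $O(1)$ per operation.

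### 2.2 Serving an Access

The algorithm has a parameter $K\ge6$, fixed in Section 5. Initially all leaves are children of the root. An access to $g=3x$ has two phases.

**Search.**

1. Apply Open, and let $F$ be the old root.
2. While $F\ne w_g$, let $Y$ be the child of $F$ on the path to $w_g$.
   - If $Y$ has at least $K$ siblings on each side, apply Split$(F,Y)$.
   - Otherwise choose a side on which $Y$ has the fewest siblings. Flip the rim edge on that side of $F$ until $Y$ is on the rim.
   - In either case, set $F\leftarrow Y$.
3. Flip the rim edge on the left of $w_g$ until $w_{g-1}$ is on the rim. The root now owns $g$.

**Cleanup.** Call an internal rim vertex *small* if it has at most five children. While small vertices exist, perform a *round*. List the vertices that are currently small. Dissolve one with the fewest children, and then the other listed vertices, working outward from it on each side.

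**Lemma 3.** *All these operations are legal, and every access ends in a clean state.*

*Proof.* During the search, a vertex other than the current $F$ loses a child only as a rim neighbor of $F$. The lifted child then separates it from all later current vertices, so this happens to it at most once.

A current vertex with $d$ children is either split into parts with at least $K$ children each, or loses at most $(d+1)/2$ children. The old root has $d\ge4$ after Open, and all other vertices have $d\ge6$. So the old root keeps at least one child, and every other internal vertex keeps at least two.

In a round, a listed vertex loses at most one child before it is dissolved, and the first loses none. An unlisted vertex loses at most one child on each side, so it keeps at least four. Thus no flip takes an only child. Each round removes a vertex, so cleanup terminates.

Finally, the rim contains $w_0,w_{g-1},w_g,w_N$. It has at least two further vertices because $3\le g\le N-2$. ∎

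### 2.3 Fans, Turns and Splits

A *sweep* is a maximal sequence of consecutive flips in a search, or the sequence of flips on one side of a vertex being dissolved. Within a sweep, the next flipped edge is always one of the two rim edges at the vertex just lifted.

The *pivot* of a flip is the endpoint that its edge shares with the next flipped edge. For the last flip of a sweep, take the endpoint that does not lose a child. A flip is a *slide* if its pivot loses a child, and a *turn* otherwise. A turn is left or right according to the triangle below its edge.

A *fan* is a maximal block of a sweep with a common pivot. It consists of turns followed by slides: after a slide, the triangle below the next edge is a former top triangle of the pivot. These two parts, when nonempty, are its *runs*.

Over the whole execution, let $\Phi$ count the fans in searches, $U$ the turns, $S$ the splits and $Z$ the dissolved vertices. Then $Z\le S+m+1$.

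A dissolution has $O(1)$ runs and at most four slides. In a search, slides take children only from the current $F$, and only up to $Y$. Such a run has at most $K$ slides, and leaves $F$ at least $(d-1)/2\ge d/4$ of its $d$ children. Hence

$$\text{cost}=O(n+m+S+U+K\Phi).\tag{1}$$

The constants in the next two sections do not depend on $K$.

## 3 Counting Fans

**Theorem 4.** $\Phi=O(\mathrm{OPT}+n+S)$.

### 3.1 The Volume of a Triangulated Sphere

A *sphere* is a simplicial triangulation $G$ of $S^2$. Let $V$ be its vertex set and $\Pi(G)$ its dual simple polytope, whose faces correspond to $V$. Reflecting $\Pi(G)$ in its faces gives the closed orientable 3-manifold

$$M(G)=\{x\in[-1,1]^V:\ \{v:|x_v|<1\}\text{ is empty or a simplex of }G\},$$

which is tiled by $2^{|V|}$ copies of $\Pi(G)$. Let $v_3$ and $v_8$ be the volumes of the regular ideal tetrahedron and octahedron. Let $\|\cdot\|$ denote the Gromov norm, and define

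$$\operatorname{vol}(G)=v_3\|M(G)\|/2^{|V|}.$$

Triangulating $\Pi(G)$ shows that $0\le\operatorname{vol}(G)=O(|V|)$.

We use the following standard properties [12, 20, 22].

- A map $M\to M'$ of degree $k$ gives $\|M\|\ge|k|\,\|M'\|$, with equality for coverings.
- The norm is subadditive under gluing along tori, and additive if the tori are incompressible. It vanishes on solid tori.
- If the interior of $M$ is complete hyperbolic of finite volume, that volume is $v_3\|M\|$.

We also use the theorem of Agol, Storm and Thurston [2, Theorem 9.1]. If $M$ is as in the last item, $\Sigma\subset M$ is an embedded incompressible surface, and $D$ is the double of $M$ cut along $\Sigma$, then $\|M\|\ge\frac12\|D\|$.

Call a sphere other than the tetrahedron *good* if every 3-cycle bounds a triangle, every induced 4-cycle is the link of a vertex, and no two vertices of degree four are adjacent. By Andreev's theorem [3, Theorem 2.1], shrinking the quadrilaterals of $\Pi(G)$ to ideal vertices then gives a right-angled hyperbolic polyhedron. Its volume is $\operatorname{vol}(G)$, by additivity. Atkinson [3, Theorem 2.4] proved that a good sphere with $t$ triangles satisfies

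$$\operatorname{vol}(G)\ge(t-8)\,v_8/32.\tag{2}$$

To *cut* a sphere along an induced cycle, separate its two sides and close each with a new vertex joined to the whole cycle.

**Lemma 5.**

*(a) If $f:G\to G'$ is simplicial and some triangle of $G'$ is the image of exactly one triangle, then $\operatorname{vol}(G)\ge\operatorname{vol}(G')$.*

*(b) Cutting along an induced 4-cycle preserves the sum of the volumes.*

*(c) Let $G$ be good. Let $C_1,C_2$ be noncrossing induced cycles, each with at least five vertices of degree greater than four. The cycles may share vertices and edges. Cutting along both gives three spheres of total volume at most $\operatorname{vol}(G)$.*

*Proof.* (a) The formula $x'_u=\prod_{f(v)=u}x_v$ defines a map $M(G)\to M(G')$. A 3-cube belonging to the distinguished triangle has $2^{|V|-|V'|}$ preimage cubes. Cubes are oriented by the product of their fixed coordinates, so all these preimages count with the same sign.

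(b) An induced cycle $C$ determines a disc in $\Pi(G)$ whose boundary crosses the faces of $C$ in order. The disc lifts to closed surfaces in $M(G)$. These are $\pi_1$-injective, because forgetting the coordinates outside $C$ gives a retraction up to homotopy. For a 4-cycle they are tori. Closing a side with a new vertex amounts to doubling along these tori, so additivity applies.

(c) Choose the two discs disjoint, and let $\Sigma$ be their preimage. Cut $M(G)$ along the tori over the quadrilateral faces. Each piece is hyperbolic and meets $\Sigma$ in incompressible surfaces of negative Euler characteristic. Apply the Agol–Storm–Thurston inequality to each piece, and glue the doubles back along tori. This gives $\|M(G)\|\ge\frac12\|D\|$, where $D$ is the double of $M(G)$ cut along $\Sigma$.

The components of $D$ cover the reflection orbifolds of the three resulting polytopes, each with total degree $2^{|V|+1}$. Multiplicativity under coverings finishes the proof. ∎

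Suppose a sphere contains the barycentric subdivision of a triangulated surface $\Delta$, and every edge midpoint of $\Delta$ has degree four in the sphere. A *move* inserts a vertex in a triangle of $\Delta$, or flips an edge between two triangles of $\Delta$, keeping it simplicial. The *sum* of two such spheres removes one subdivided triangle from each and identifies the boundaries.

**Lemma 6.** *Start with one good sphere, or with two that are summed at some point. After $k$ moves, the volume exceeds the initial total by at most $kv_8$.*

*Proof.* In the hyperbolic polyhedron, each triangle of $\Delta$ gives an ideal triangular face. For a sum, glue the two polyhedra along these faces.

For a move, attach a regular ideal octahedron. This is the polyhedron of the subdivided boundary of a tetrahedron, so four of its faces represent triangles and four represent vertices. Attach it along one triangle face for an insertion, and along two for a flip.

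Right angles add to $\pi$ along the glued edges. The result is therefore a hyperbolic manifold with geodesic faces and right-angled corners. Its volume is the initial total plus $kv_8$. It is complete, because cusp cross-sections are rectangles and can be chosen with all sides on triangle faces of the same small length, so that they match.

Topologically, the result is the polytope of the final sphere $G'$, with the quadrilaterals at its unburied cusps removed and with one arc removed for each flip. The arc for a flipped edge $ac$ joins faces $a$ and $c$. Reflecting gives a hyperbolic structure on $M(G')$ minus tori and circles. Filling the circles and gluing along the tori does not increase the norm. ∎

### 3.2 The Potential

Let $H$ and $\Delta$ be triangulated discs with the same boundary cycle. Form the sphere $G(H,\Delta)$ by gluing them, subdividing $\Delta$ barycentrically, and joining each boundary midpoint to the opposite vertex of its triangle in $H$.

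**Lemma 7.** *Suppose neither disc has a chord of the boundary. Suppose also that each interior vertex of $H$ has five paths to the boundary that share only their starting point. Then $G(H,\Delta)$ is good.*

*Proof.* A cycle of length at most four in $H$ cannot enclose a vertex, since it would meet all five paths. So it bounds a triangle or has a diagonal.

In a barycentric subdivision, every 3-cycle bounds a triangle. An induced 4-cycle consists of two incomparable cells contained in two other incomparable cells. These must be the ends of an edge and its two triangles, which form the link of its midpoint.

A 4-cycle on the $H$ side through a boundary midpoint has a chord. An induced 4-cycle meeting both interiors passes through the ends of a boundary edge, because $\Delta$ has no chord. It is then the link of the midpoint of that edge.

Finally, the vertices of degree four are exactly the midpoints, and these are pairwise nonadjacent. ∎

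We encode an offline BST $T^*$ on $[n]$ by a disc $\Delta(T^*)$. Its boundary is $w_0\cdots w_N$, and its interior vertices are $y_0,\dots,y_N$. It has the following triangles.

- The collar triangles are $(w_{i-1},w_i,y_i)$ and $(y_i,w_i,y_{i+1})$, with indices modulo $N+1$.
- A node $x$ whose subtree has keys $i,\dots,j$ contributes the pentagon $y_{3i-2}\,y_{3x-1}\,y_{3x}\,y_{3x+1}\,y_{3j+2}$. For the root, add $y_0$ to obtain a hexagon. Each polygon is triangulated from $y_{3x}$.

The potential is $\operatorname{vol}(G(H,\Delta(T^*)))$, where $H$ is the current clean state. Lemma 7 applies, since paths down from distinct children are disjoint. A rotation in $T^*$ changes only two polygons, so it amounts to $O(1)$ moves. By Lemma 6 it raises the potential by $O(1)$.

### 3.3 The Effect of an Access

Fix an access to $g=3x$, with $x$ at the root of $T^*$. Let $H$ and $H'$ be the states before and after it. Put $\Delta=\Delta(T^*)$ and $G=G(H,\Delta)$.

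At the end of the search, let $P_L$ be the rim from $w_0$ to $w_{g-1}$, and let $P_R$ be the rim from $w_g$ to $w_N$. Identify the two copies of each split vertex. Then $P_L$ and $P_R$ are noncrossing paths in $H$ that meet exactly in the split vertices. Between them lie the triangle used by Open and, for each sweep, the strip of triangles below its flipped edges.

Both paths are induced. An edge of $H$ between vertices on these paths was either flipped, or is a final rim edge, or is $w_0w_N$. A flipped edge joins $P_L$ to $P_R$. The only flipped edge that can meet a split vertex $F$ is $FY$, and it is then the first edge of its sweep. Two split vertices are adjacent only along such an edge $FY$, because one is an ancestor of the other. The edge $FY$ belongs to each path that contains both of its ends, so it is never a chord.

Close $P_L$ by $w_{g-1}y_gy_0w_0$, and close $P_R$ by $w_gy_gy_0w_N$. After inserting midpoints, these are induced cycles of $G$. Cutting along them gives spheres $G_L,G_{\rm mid},G_R$, and Lemma 5(c) yields

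$$\operatorname{vol}(G)\ge\operatorname{vol}(G_L)+\operatorname{vol}(G_{\rm mid})+\operatorname{vol}(G_R).\tag{3}$$

**Lemma 8.** *If the sweeps of the search have $f_1,f_2,\dots$ fans, then $\operatorname{vol}(G_{\rm mid})\ge\frac{v_8}{16}\sum_i(f_i-5)$.*

*Proof.* Let $c,c'$ be the two new vertices of $G_{\rm mid}$. Consider a sweep with $f\ge6$ fans and flipped edges $e_1,\dots,e_s$. Let $a$ be the split vertex preceding it, or $y_0$ if there is none. Let $b$ be the split vertex following it, or $y_g$ if there is none.

The cycle $acbc'$ is induced and encloses the strip of the sweep. These regions have disjoint interiors for different sweeps. By Lemma 5(b), it suffices to bound the volume of each piece cut off in this way. Let $z$ be the vertex closing the piece.

The edges $e_2,\dots,e_s$ have no split endpoint. Within the enclosed region, map the vertices before $e_2$ to $a$, and those after $e_s$ to $b$. Between $e_2$ and $e_s$, contract path edges until each fan has one triangle left. At least $f-2$ triangles remain, with pivots on alternating sides.

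This is a map as in Lemma 5(a) onto the following sphere $W_k$, with $k\ge f+2\ge8$. It has vertices $a=u_1,u_2,\dots,u_k=b$, and $u_iu_j$ is an edge when $1\le|i-j|\le2$. The vertices $u_2,\dots,u_{k-1}$ are joined alternately to $c$ and $c'$. Both $a$ and $b$ are joined to $c$ and $c'$, and $z$ is joined to $a,c,b,c'$.

Every 3-cycle of $W_k$ bounds a triangle, and the graph on the $u_i$ is chordal. An induced 4-cycle therefore passes through $c$ or $c'$. Inspecting common neighbors shows that it is the link of $u_2$, $u_{k-1}$ or $z$. These are the only vertices of degree four, and they are pairwise nonadjacent. So $W_k$ is good. It has $2k+2$ triangles, and (2) gives $\operatorname{vol}(W_k)\ge(f-1)v_8/16$. ∎

**Lemma 9.** $\operatorname{vol}(G(H',\Delta))\le\operatorname{vol}(G_L)+\operatorname{vol}(G_R)+O(1)$.

*Proof.* Let $H_L$ be the part of $H'$ spanned by the root and the subtrees of its children from $w_0$ to $w_{g-1}$. Add three triangles joining the root to the path $w_{g-1}y_gy_0w_0$. Let $\Delta_L$ be the corresponding side of that path in $\Delta$. Define $H_R$ and $\Delta_R$ symmetrically.

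Cleanup only contracts edges at the root. Hence Lemma 5(a) gives $\operatorname{vol}(G(H_L,\Delta_L))\le\operatorname{vol}(G_L)$. The sphere $G(H_L,\Delta_L)$ is good by Lemma 7. For the five paths from the root, use $w_0,w_{g-1},y_0,y_g$ and one further child. The same holds on the right.

Insert a vertex in the triangle of $\Delta_L$ on the edge $y_0y_g$, and likewise in $\Delta_R$. Sum the spheres along the two new triangles on that edge, identifying the inserted vertices as one vertex $t$. Now $H_L$ and $H_R$ meet along $y_0y_g$. Their complement is $\Delta$ without the triangles $(w_{g-1},w_g,y_g)$ and $(w_N,w_0,y_0)$, and with its edge $y_0y_g$ subdivided by $t$.

In this complement, the neighbors of $y_g$ are, in order,

$$w_{g-1},\ y_{g-1},\ y_1,\ t,\ y_N,\ y_{g+1},\ w_g.$$

Insert a vertex $y'_g$ in the first triangle at $y_g$. Flip in order the five edges from $y_g$ to the middle five neighbors, and then flip $y_gy'_g$. Now $y'_g$ has taken the place of $y_g$, the edge $w_{g-1}w_g$ is restored, and $y_g$ lies on its other side. Do the same at $y_0$, whose neighbors are $w_0,y_1,t,y_N,w_N$. We have used $O(1)$ moves, so Lemma 6 applies.

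Finally, contract $t$ into $y'_g$. Map to a single vertex the two roots, the old $y_0$ and $y_g$, and the barycenters of the edges and triangles at these two old vertices. The image is $G(H',\Delta)$, and Lemma 5(a) applies. ∎

*Proof of Theorem 4.* By (3) and Lemmas 8 and 9, an access lowers the potential by at least $\frac{v_8}{16}\sum_i(f_i-5)-O(1)$. The searches contain at most $m+S$ sweeps in total. The potential starts at $O(n)$, is never negative, and gains $O(\mathrm{OPT})$ from the rotations of $T^*$. ∎

## 4 Counting Turns

**Theorem 10.** $U=O(\lambda Q)$, *where $Q=\Phi+S+m+n$.*

We show that neighboring triangles turn in a rigid rhythm, except near the ends of runs. We then show that this rhythm cannot last long on average.

### 4.1 Tokens

Place a token on each triangle. A flip replaces an upper and a lower triangle by two new ones. Move the lower token to the new triangle that does not contain the pivot, with the root taking the place of the pivot. We say that this token *makes* the flip. Move the upper token to the other new triangle.

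A slide has the token's apex as pivot and leaves it on the same base. A left turn has its right corner as pivot, and changes the roles of its corners by

$$(\text{right},\text{apex},\text{left})\longmapsto(\text{apex},\text{left},\text{right}).\tag{4}$$

A flip is *inner* if it is neither first nor last in its run. If a token makes an inner flip, its two neighbors across the sides at the pivot make the preceding and following flips. They remain its neighbors across the corresponding sides. Its third side is unchanged.

Every operation other than an inner flip *disturbs* $O(1)$ tokens: those on triangles that it creates, destroys or separates from a neighbor. Open, Split and Remove create and discard tokens as needed. The upper token is the same throughout a run, and it is disturbed by the first flip.

For a turn $e$, let $t(e)$ be the index of its run in the execution. Let $\sigma e$ be the next turn of the same token, and let $\delta e$ be the next flip of the same run. Both $\sigma$ and $\delta$ are partial injections.

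Call $e$ *regular* if $\sigma^2e$ exists, its token is undisturbed from $e$ through $\sigma^2e$ inclusive, and $t(\sigma e)-t(e)\le N$.

There are $O(Q)$ runs, disturbances and tokens in all. A wait of more than $N$ runs includes a run whose index is a multiple of $N$, and only $O(N)$ tokens exist at any time. Thus $O(Q)$ turns are irregular.

**Lemma 11.** *If $e$ and $\delta e$ are regular, then $\sigma e=\delta\sigma^2\delta e$.*

*Proof.* By symmetry, suppose their run consists of left turns.

After a left turn, the triangle below the token's base is left: it was the top triangle of the key just lifted. This remains so until the token next turns or is disturbed, since a stack changes only at its top. If the token's next turn is inner, the triangle below makes the following turn of the same run. So that run is left as well. All the turns considered here are therefore left turns.

After $e$ and $\delta e$, the two tokens occupy triangles $\tau=(R,A,B)$ and $\tau'=(R,B,C)$. Keep these names for their corners. By (4), the next turn of $\tau$ has pivot $B$, while the next two turns of $\tau'$ have pivots $C$ and then $B$.

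The tokens stay adjacent across $RB$ until the first of them turns at $B$. That flip is inner, so the other turns at $B$ immediately afterward. These two turns are $\sigma e$ and $\sigma^2\delta e$. At that time $RB$ is the base of $\tau'$, so $\tau'$ goes first. ∎

### 4.2 Reducing the Range

Call two nonnegative sequences $(a_j)_{j\ge0}$ and $(b_j)_{j\ge0}$ *$q$-interlocked* if

$$a_{3i}\ge b_{3i}+b_{3i+1}\quad\text{and}\quad b_{3i+2}\ge a_{3i+1}+a_{3i+2}\qquad(0\le i<q).\tag{5}$$

Call a sequence *full* if every three consecutive terms sum to at least 1.

**Lemma 12.** *There is a map $\Psi$ on nonnegative sequences that commutes with deleting the first term and has these properties.*

*(a) If all $a_j\le M$, then all $(\Psi a)_j\le16\log(1+M)$.*

*(b) If $a$ is full, so is $\Psi a$.*

*(c) If $a,b$ are $q$-interlocked, then $\Psi a,\Psi b$ are $(q-3)$-interlocked.*

*Proof.* For $j\ge2$ put

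$$a_j^*=\log\Big(1+\frac{a_j}{1+a_{j-1}+a_{j-2}}\Big)+\log\Big(1+\frac{a_j}{1+a_{j+1}+a_{j+2}}\Big),$$

and let $(\Psi a)_j=4(a^*_{j+3}+a^*_{j+6})$. Part (a) is immediate.

For (b), three consecutive terms of $\Psi a$ sum to four times the sum of six consecutive terms of $a^*$. Among these six indices, choose $j$ with $a_j$ largest. Then $a_j\ge1/3$, and either both predecessors or both successors of $j$ are among the six. So $a_j^*\ge\log(6/5)>1/4$.

For (c), let $1\le i\le q-2$. The first logarithms in $b^*_{3i}$ and $b^*_{3i+1}$ sum to at most

$$\log\frac{1+b_{3i-1}+b_{3i}+b_{3i+1}}{1+b_{3i-1}}\le\log\Big(1+\frac{a_{3i}}{1+a_{3i-1}+a_{3i-2}}\Big),$$

where the inequality uses (5). The second logarithms are handled in the same way, using $b_{3i+2}\ge a_{3i+1}+a_{3i+2}$. Hence $a^*_{3i}\ge b^*_{3i}+b^*_{3i+1}$.

Exchanging the roles of the sequences gives $b^*_{3i+2}\ge a^*_{3i+1}+a^*_{3i+2}$. This uses (5) at $i$ and $i+1$. Adding the starred inequalities at $i+1$ and $i+2$ proves (c). ∎

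*Proof of Theorem 10.* For a turn $e$, define $a(e)_j=t(\sigma^{j+1}e)-t(\sigma^je)$ if $e,\sigma e,\dots,\sigma^je$ are all regular, and $a(e)_j=1$ otherwise. All terms lie in $[1,N]$.

By Lemma 12(a), some $k=O(\lambda)$ applications of $\Psi$ bring every such sequence into $[0,128]$. Put $\ell(e)=(\Psi^ka(e))_0$ and $\Lambda=\sum_e\ell(e)$.

If $e$ and $\sigma e$ are regular, Lemma 12(b) gives $\ell(e)+\ell(\sigma e)+\ell(\sigma^2e)\ge1$. Therefore

$$3\Lambda\ge U-O(Q).\tag{6}$$

Call $e$ *deep* if $\sigma^je$ and $\sigma^j\delta e$ exist and are regular for $0\le j\le9k+2$. All but $O(\lambda Q)$ turns are deep. For a deep $e$, Lemma 11 takes the consecutive pair $(e,\delta e)$ to the consecutive pair $(\sigma^2\delta e,\sigma e)$, and that pair to $(\sigma^3e,\sigma^3\delta e)$. Repeating this gives

$$t(\sigma^{3i}e)=t(\sigma^{3i}\delta e)\quad(i\le3k+1),\qquad t(\sigma^{3i+1}e)=t(\sigma^{3i+2}\delta e)\quad(i\le3k).$$

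So $a(e)$ and $a(\delta e)$ are $(3k+1)$-interlocked. Lemma 12(c) now yields

$$\ell(e)\ge\ell(\delta e)+\ell(\sigma\delta e).$$

Sum this over the deep turns. The maps $\delta$ and $\sigma\delta$ are injective, so each of their images misses only $O(\lambda Q)$ turns. Since $\ell\le128$, we obtain $\Lambda\ge2\Lambda-O(\lambda Q)$. Thus $\Lambda=O(\lambda Q)$, and (6) completes the proof. ∎

## 5 Analysis

It remains to bound the splits and choose $K$.

**Lemma 13.** *For every integer $J\ge2$,*

$$S\le N+\frac{2\Phi}{J}+\frac{2^J}{K}\,(U+2m+5Z).$$

*Proof.* Give an internal vertex with $d$ children the weight

$$h(d)=\min\Big\{1,\ \frac1J\log\Big(1+\frac{2^Jd}{K}\Big)\Big\}.$$

Since $h(d)=1$ for $d\ge K$, each split raises the total weight by at least 1. The final total is at most $N$. So $S$ is at most $N$ plus the sum of all decreases in the weights of vertices.

Losing one child lowers a weight by at most $2^J/K$. We use this bound for turns, for the two children lost in Open, and for the at most five children of each dissolved vertex.

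The remaining losses come from runs of slides in searches. There are at most $\Phi$ such runs. Each leaves its vertex at least a quarter of its children, and so lowers the weight by at most $2/J$. ∎

*Proof of Theorem 1.* Put $W=\mathrm{OPT}+n$. By Theorems 4 and 10, there is an absolute integer constant $c\ge1$ such that, for every $K\ge6$,

$$\Phi\le c(W+S)\qquad\text{and}\qquad U+2m+5Z\le c\lambda(W+S).$$

Choose $J=8c$ and $K=4c\,2^J\lambda$. Lemma 13 gives $S\le N+\frac12(W+S)$, so $S=O(W)$. It follows that $\Phi=O(W)$ and $U=O(\lambda W)$.

Since $K=O(\lambda)$, equation (1) bounds the total cost by $O((\mathrm{OPT}+n)\log^* n)$. The algorithm uses only the current state and the current access, and each of its operations is computable in polynomial time. ∎
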